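\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\JJ}{\mathbb{J}}
\newcommand{\FL}{\mathcal{F}L}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dl}{\delta}
\newcommand{\ld}{\lambda}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\ft}{\widehat}
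\newcommand{\wt}{\widetilde}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Av}{Av}

\title[Energy cascades for gKdV]{Energy cascades for periodic generalized Korteweg-de Vries equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the periodic generalized Korteweg-de Vries equations (gKdV) with a quartic or higher power nonlinearity can move energy between frequencies in an arbitrary way. Every continuous path of probability measures on the half-line is followed, up to a dilation and an arbitrarily small error, by the normalized energy spectrum of a small smooth solution. We also construct solutions whose $H^s$-norm is arbitrarily small initially and arbitrarily large at a later time, for every $s>0$ other than $s=1$. The same holds in the Fourier-Lebesgue spaces, including those that carry the Gibbs measures. The proof uses rational points on elliptic curves to build closed networks of five-wave resonances, in which modes of very low frequency act as a slowly varying control on the others.
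\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the long-time behavior of real-valued solutions to the generalized Korteweg-de Vries equation (gKdV) posed on the circle $\T=\R/2\pi\Z$:
\begin{equation}\label{gkdv}
\begin{cases}
\dt u+\dx^3u=\pm\dx(u^k),\\
u|_{t=0}=u_0,
\end{cases}
\end{equation}
with an integer power $k\ge2$. Smooth solutions conserve the mean, the mass $\int_\T u^2dx$ and the energy
\[
H(u)=\frac12\int_\T(\dx u)^2dx\pm\frac1{k+1}\int_\T u^{k+1}dx .
\]
For $k=2$ (KdV) and $k=3$ (mKdV), these are the first terms of an infinite sequence of conservation laws \cite{MGK}, and a solution that starts small in $H^s(\T)$, $s\in\mathbb N$, stays small forever. Our aim is to describe how far this rigidity breaks down when $k\ge4$.

The statistical approach to such equations, which goes back to Lebowitz-Rose-Speer \cite{LRS}, describes the long-time dynamics by the Gibbs measure $Z^{-1}e^{-H(u)}du$. Its invariance under \eqref{gkdv} is due to Bourgain \cite{B94} for $k=2,3$. Richards \cite{R} treated the gauged quartic equation, and Chapouto-Kishimoto \cite{CK} settled the case $k\ge4$ by solving \eqref{gkdv} in the Fourier-Lebesgue spaces $\FL^{s,p}(\T)$, with norm
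\[
\|f\|_{\FL^{s,p}}=\big\|\jb n^s\ft f(n)\big\|_{\ell^p_n},\qquad \jb n=(1+n^2)^{1/2}.
\]
These results leave two questions open. First, invariance is used in \cite{CK} in place of a deterministic a priori bound. For mKdV such bounds are available at low regularity \cite{KVZ,OW,Ch}, and one would like to know whether they can exist for $k\ge4$. Second, the Gibbs measure is a reasonable model only if the nonlinearity is able to redistribute energy among the Fourier modes. Invariance says nothing about this, since it also holds for the linear equation. Ergodicity of the Hamiltonian flow appears to be out of reach; see \cite{CFL} for relaxation to equilibrium in a related model with noise. A basic deterministic form of the question, emphasized by Bourgain \cite{B00}, is whether energy can travel to high frequencies and make the $H^s$-norms with $s>1$ grow.

Let us review what is known about such growth. For \eqref{gkdv}, upper bounds that are polynomial in time were obtained by Staffilani \cite{St}; see also \cite{PTV}. Under a nondegeneracy condition on the nonlinearity, Bernier-Gr\'ebert \cite{BG} showed that most small solutions are stable for very long times. The first examples of growth are due to Bourgain \cite{B95a,B95b,B96}, for particular equations of Schr\"odinger, KdV and wave type chosen for this purpose. The result closest to ours is that of Colliander-Keel-Staffilani-Takaoka-Tao \cite{CKSTT}. For the cubic nonlinear Schr\"odinger equation (NLS) on $\T^2$ and any $s>1$, they found solutions whose $H^s$-norm goes from arbitrarily small to arbitrarily large. This was made quantitative in \cite{GK}, extended to higher powers in \cite{GHP}, and adapted to $0<s<1$ in \cite{Ha,GHHMP}. It led to unbounded orbits on $\R\times\T^2$ in \cite{HPTV}.

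These works on NLS rely on the nontrivial four-wave resonances of $\Z^2$, which have no counterpart for the dispersion relations $n^2$ and $n^3$ on $\Z$. On the circle, large growth is known for equations with weak or no dispersion, such as the half-wave equation \cite{GG} and a fractional quasilinear NLS \cite{MM}. For the quintic NLS, periodic exchanges among a few modes were found in \cite{GT}. To the best of our knowledge, the analogue of the theorem of \cite{CKSTT} was not known for \eqref{gkdv} for any $k$. Our first result establishes it for every non-integrable power and both signs.

\begin{theorem}\label{th:growth}
Let $k\ge4$, $s>0$ and $1\le p\le\infty$, with $(s,p)\ne(1,2)$. For every $\dl>0$ and $K>0$ there exist $T>0$ and a smooth solution $u$ of \eqref{gkdv} on $[0,T]$ such that
\[
\|u(0)\|_{\FL^{s,p}}<\dl\qquad\text{and}\qquad\|u(T)\|_{\FL^{s,p}}>K .
\]
In particular, this holds in $H^s(\T)$ for every $s>0$ with $s\neq1$.
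\end{theorem}

\begin{remark}
(i) The statement is false in $L^2(\T)$ and in $H^1(\T)$, by conservation of mass and energy. It is also false for $k=2,3$ in $H^s(\T)$, $s\in\mathbb N$.

(ii) Theorem~\ref{th:growth} answers the first question above. In the spaces used in \cite{CK}, there is no estimate of the form $\sup_t\|u(t)\|\le C(\|u_0\|)$ with $C$ locally bounded, even for small data.

(iii) If $0<s<\frac1{k-1}$, the proof allows $T$ to be arbitrarily small, which is norm inflation. For $k=4,5,6$, this range contains Sobolev exponents above the scaling exponent $\frac12-\frac2{k-1}$.
\end{remark}

We turn to the second question. For a nonconstant $f\in H^1(\T)$ and $N>0$, the \emph{energy spectrum of $f$ at scale $N$} is the probability measure
\[
\sigma_N[f]=\frac{\sum_{n\ge1}n^2|\ft f(n)|^2\,\boldsymbol\delta_{n/N}}{\sum_{n\ge1}n^2|\ft f(n)|^2}
\]
on $[0,\infty)$, where $\boldsymbol\delta_x$ is the Dirac mass at $x$. We write $\dist$ for the bounded Lipschitz distance, which metrizes weak convergence of probability measures. Our main result says that, at this macroscopic level, the evolution of the energy spectrum obeys no constraint at all.

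\begin{theorem}\label{th:spectrum}
Let $k\ge4$, let $(\sigma_\tau)_{0\le\tau\le1}$ be any weakly continuous path of probability measures on $[0,\infty)$, and let $\dl>0$. Then there exist a real trigonometric polynomial $\phi$ and $N,T>0$ with the following property. For every $0<\eps\le1$, the solution of \eqref{gkdv} with $u_0=\eps\phi$ is smooth on $[0,\eps^{1-k}T]$ and satisfies
\[
\sup_{0\le\tau\le1}\dist\Big(\sigma_N\big[u(\tau\eps^{1-k}T)\big],\,\sigma_\tau\Big)<\dl .
\]
\end{theorem}

For example, the uniform measure on $[0,1]$ corresponds to equipartition of energy among the frequencies up to $N$, which is the spectrum of the truncated Gibbs measure for large $N$. By Theorem~\ref{th:spectrum}, an arbitrarily small solution can start with its energy in a narrow band, reach equipartition, and then collect its energy in any other narrow band. Prescribed patterns of exchange among a few resonant modes were constructed for some equations on $\T^2$ in \cite{GGMP}. We are not aware of an earlier result in which the whole spectrum follows an arbitrary path.

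As in \cite{CKSTT}, we prove both theorems by finding a finite set of frequencies that is closed under resonances, constructing an orbit of the resulting system of ODEs, and comparing it with a solution of the PDE. The mechanism that produces the orbit is different. We expand around a small nonzero mean, so that five-wave resonances are present for every $k\ge4$. The main difficulty is that each mode shifts its own frequency by an amount proportional to its intensity. This effect is much stronger than the five-wave coupling, and it detunes a resonance as soon as a small fraction of the energy has moved.

We make use of this shift, rather than trying to remove it. It has a definite sign, so it produces stable phase-locked equilibria, and a solution stays near such an equilibrium when the parameters vary slowly. This is the principle known in physics as autoresonance \cite{FF}, where the slow variation comes from an external drive. Equation \eqref{gkdv} has no drive. However, because of the derivative in the nonlinearity, a mode of frequency $m$ evolves at a rate proportional to $m$, so modes of very low frequency behave as slow parameters. We couple each active mode to a nearby frequency through triples of such slow modes. Each triple contributes one term $be^{i\omega\tau}$ to the coupling, with $b$ and $\omega$ at our disposal, and we can therefore move the equilibrium along any path allowed by the resonances. The triples are rational points on an elliptic curve. They also serve to link nearby frequencies at negligible cost, which reduces the description of the allowed paths to a classification of collision invariants.

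\begin{remark}
Our solutions are special, and they have a small nonzero mean. We obtain no bound on $T$ in terms of $\dl$ and $K$. We do not construct a single solution that is unbounded in $H^s(\T)$, and we make no claim about the ergodicity of the Gibbs measure.
\end{remark}

\smallskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:notation} defines resonance networks and the resonant system, and states the auxiliary lemmas. In Section~\ref{sec:slow}, we show that every path allowed by a network is followed by a solution of \eqref{gkdv}. In Section~\ref{sec:main}, we construct the networks and prove Theorems~\ref{th:growth} and~\ref{th:spectrum}. Appendix~\ref{ap:curve} deals with rational points on the resonance curves, and Appendix~\ref{ap:lemmas} contains the proofs of two approximation lemmas.

\section{Notations, resonance networks and the resonant system}\label{sec:notation}

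We write $A\lesssim B$ if $A\le CB$ with $C$ independent of the parameters being varied, and $A\sim B$ if $A\lesssim B\lesssim A$. Fourier coefficients are normalized by $\ft f(n)=\frac1{2\pi}\int_\T fe^{-inx}dx$. For a finite set $I$, we denote by $(e_j)_{j\in I}$ the standard basis of $\R^I$. For $c\in\Z^I$ we set $|c|=\sum_j|c_j|$.

A \emph{frequency vector} is a family $\ld=(\ld_j)_{j\in I}$ of nonzero rational numbers with distinct absolute values. We set $\ld^3=(\ld_j^3)_{j\in I}$. If $a=\pm\ld_j$, we write $e(a)=\pm e_j$, with the same sign. A \emph{resonance} is a vector $c\in\Z^I$ such that $c\cdot\ld=c\cdot\ld^3=0$. Note that
\begin{equation}\label{five}
|c|\ge5\quad\text{for every resonance }c\ne0 .
\end{equation}
Indeed, if $|c|\le4$, list the numbers $\sgn(c_j)\ld_j$ with multiplicity $|c_j|$, and add zeros to obtain four numbers $x_1,\dots,x_4$ with sum zero. Since $0=\sum x_l^3=-3(x_1+x_2)(x_1+x_3)(x_2+x_3)$, they cancel in pairs. This forces $c=0$.

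\begin{definition}\label{def:network}
A \emph{network} consists of a frequency vector $\ld$ and linearly independent resonances $\ell_1,\dots,\ell_R$, called \emph{reactions}, with the following two properties.
\begin{enumerate}
\item[(N1)] Each $\ell_r$ has five entries equal to $\pm1$, and its other entries vanish.
\item[(N2)] Let $\RR\subset\Z^I$ be the lattice generated by the reactions. If $c\in\Z^I$, $|c|\le k+1$ and $(c\cdot\ld)^3=c\cdot\ld^3$, then $c\in\RR$ or $c\in\RR\pm e_j$ for some $j$.
\end{enumerate}
We denote the real span of $\RR$ by $\RR_\R$. An \emph{extension} of a network is a network obtained from it by adding frequencies and reactions. Vectors indexed by $I$ are then extended by zero.
\end{definition}

The empty family is a network. By (N2), every resonance with $|c|\le k+1$ belongs to $\RR$.

All our reactions come from the curves
\[
\CC(a,b)=\big\{m\in\R^3:\ m_1+m_2+m_3=a-b,\ \ m_1^3+m_2^3+m_3^3=a^3-b^3\big\}.
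\]
Set $\beta=(1,1,-2)$ and let $\nu(a,b)$ be the real cube root of $(b^3-a^3)/6$. The next lemma is proved in Appendix~\ref{ap:curve}.

\begin{lemma}\label{lm:curve}
There exists $c_*\in(0,1)$ such that the following holds for all nonzero real numbers $a,b$ with $0<|b/a-1|<c_*$.
\begin{enumerate}
\item[(i)] The equations of $\CC(a,b)$ define a smooth projective plane cubic. In particular, the map $m\mapsto(\sum m_l,\sum m_l^3)$ is a submersion at each point of $\CC(a,b)$.
\item[(ii)] $\CC(a,b)$ contains a point of the form $\nu(a,b)(\beta+o(1))$, where $o(1)\to0$ as $b/a\to1$.
\item[(iii)] If $a,b\in\Q$, then the rational points are dense in $\CC(a,b)$.
\end{enumerate}
\end{lemma}

We say that $(a,b)$ is a \emph{close pair} if $0<|b/a-1|<c_*$.

\begin{lemma}\label{lm:extension}
Consider a network with frequency vector $\ld$.
\begin{enumerate}
\item[(i)] For all but finitely many $m\in\Q$, adding the frequency $m$ and no reaction gives a network.
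\item[(ii)] Let $a,b\in\{\pm\ld_j:j\in I\}$ form a close pair. For all but finitely many rational points $m\in\CC(a,b)$, adding the frequencies $m_1,m_2,m_3$ and the reaction
\[
\ell=e(a)-e(b)-e(m_1)-e(m_2)-e(m_3)
\]
gives a network.
\end{enumerate}
\end{lemma}

\begin{proof}
Only finitely many vectors $c$ occur in (N2). In both parts, it thus suffices to check the conclusion of (N2) for those $c$ whose equation holds for infinitely many $m$.

(i) Exclude $m=0$ and $m=\pm\ld_j$. Write $c=(c',t)\in\Z^I\times\Z$, and suppose that
\begin{equation}\label{onevar}
(c'\cdot\ld+tm)^3=c'\cdot\ld^3+tm^3
\end{equation}
for infinitely many $m$, and hence for all $m$. If $t=0$, apply (N2) to $c'$. Otherwise, comparing coefficients gives $t=\pm1$ and $c'\cdot\ld=c'\cdot\ld^3=0$. Then $c'\in\RR$, and $c$ has the required form.

(ii) A smooth cubic is irreducible, so it meets each line in finitely many points. Hence, with finitely many exceptions, the new frequencies are nonzero and all absolute values are distinct. The reaction $\ell$ is independent of the earlier ones because it involves new indices.

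Write $c=(c',t)\in\Z^I\times\Z^3$, and suppose that the polynomial
\[
(c'\cdot\ld+t\cdot m)^3-c'\cdot\ld^3-t\cdot m^3
\]
has infinitely many zeros on $\CC(a,b)$. By B\'ezout's theorem, it vanishes on the whole curve. Its cubic part then vanishes at the three points at infinity, which are the directions $(1,-1,0)$, $(1,0,-1)$ and $(0,1,-1)$. This gives $(t_l-t_{l'})^3=t_l-t_{l'}$, so any two entries of $t$ differ by at most one. Therefore
\[
t=q(1,1,1)+t',\qquad |t'|\le1,
\]
where at least two entries of $t$ equal $q$. It follows that $c+q\ell=(c'',t')$ with
\[
c''=c'+q\big(e(a)-e(b)\big),\qquad |c''|\le|c'|+2|q|\le|c|\le k+1 .
\]
On $\CC(a,b)$, the vector $c+q\ell$ satisfies the same equation as $c$. If $t'=0$, apply (N2) to $c''$. If $t'_l=\pm1$, then \eqref{onevar} holds with $(c'',t'_l,m_l)$ in place of $(c',t,m)$, for infinitely many values of $m_l$. Hence $c''\in\RR$ as in (i). In both cases $c$ has the required form.
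\end{proof}

We now attach a system of ODEs to a network. For $z\in\C^I$, let
\[
w_z(t,x)=\sum_{j\in I}\Big(z_je^{i(\ld_jx+\ld_j^3t)}+\bar z_je^{-i(\ld_jx+\ld_j^3t)}\Big),\qquad
\HH(z)=\frac1{k+1}\Av\big[(1+w_z)^{k+1}\big],
\]
where $\Av$ denotes the constant term of a trigonometric polynomial in $(t,x)$. The \emph{resonant system} is
\begin{equation}\label{res}
\dot z_j=i\ld_j\frac{\partial\HH}{\partial\bar z_j},\qquad j\in I .
\end{equation}
We call $\alpha-\alpha'\in\Z^I$ the \emph{charge} of the monomial $z^\alpha\bar z^{\alpha'}$. For $d\le k+1$, the polynomial $\Av[w_z^d]$ is the sum of all monomials of degree $d$ with charge in $\RR$, each with its multinomial coefficient. Thus \emph{$\HH$ depends only on $I$ and $\RR$, and not on the values of the frequencies}.

The function $\HH$ is invariant under $z_j\mapsto e^{i\ld_jx}z_j$, $x\in\R$. Hence $M(z)=\sum_j|z_j|^2$ is conserved by \eqref{res}. Moreover, subtracting a polynomial $F(M)$ from $\HH$ only multiplies $z_j(t)$ by $e^{-i\ld_jF'(M)t}$. By \eqref{five},
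\[
\Av[w_z]=\Av[w_z^3]=0,\qquad\Av[w_z^2]=2M,\qquad\Av[w_z^4]=12M^2-6\sum_j|z_j|^4 .
\]
Consequently, the moduli $|z_j(t)|$ do not change if we replace $\HH$ in \eqref{res} by
\begin{equation}\label{K}
\KK(z)=-6\gamma_4\sum_{j\in I}|z_j|^4+\sum_{d=5}^{k+1}\gamma_d\Av[w_z^d],\qquad\gamma_d=\frac1{k+1}\binom{k+1}d .
\end{equation}
The assumption $k\ge4$ enters through the fact that $\gamma_4,\gamma_5>0$.

We close this section with two lemmas of a standard type, on averaging and on adiabatic motion; see \cite{AKN} for background. Their proofs are in Appendix~\ref{ap:lemmas}.

\begin{lemma}\label{lm:averaging}
Consider a network with integer frequencies, a solution $z$ of \eqref{res} on $[0,T_0]$, and an integer $S\ge2$. Let $z^+=z$ and $z^-=\bar z$. For all sufficiently small $\kappa>0$, the solution of
\begin{equation}\label{veq}
\dt v+\dx^3v=\pm\kappa\,\dx(v^k),\qquad v(0,x)=1+w_{z^\pm(0)}(0,x),
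\end{equation}
is smooth on $[0,T_0/\kappa]$ and satisfies
\[
\sup_{0\le t\le T_0/\kappa}\big\|v(t)-1-w_{z^\pm(\kappa t)}(t,\cdot)\big\|_{H^S}\lesssim\kappa .
\]
\end{lemma}

\begin{lemma}\label{lm:adiabatic}
Let $\JJ$ be the standard symplectic matrix on $\R^{2d}$. Let $G_\nu$ and $g_\nu$ be smooth functions on an open set $\mathcal U\subset\R^{2d}\times\R^{d'}$, with values in $\R$ and $\R^{d'}$, that converge to $G$ and $g$ in $C^\infty_{\rm loc}(\mathcal U)$ as $\nu\to0^+$. Let $O\subset\R^{d'}$ be open, and let $Y_*:O\to\R^{2d}$ be a smooth map with graph in $\mathcal U$. Assume that, for each $\xi\in O$, $Y_*(\xi)$ is a critical point of $G(\cdot,\xi)$ with negative definite Hessian. Let $\xi_*:[0,\tau_0]\to O$ solve
\[
\xi_*'=g\big(Y_*(\xi_*),\xi_*\big).
\]
Then, for small $\nu>0$, the system
\[
\dot Y=\JJ\nabla_YG_\nu(Y,\xi),\qquad\dot\xi=\nu g_\nu(Y,\xi)
\]
has a solution on $[0,\tau_0/\nu]$ such that $(Y,\xi)(\tau/\nu)\to\big(Y_*(\xi_*(\tau)),\xi_*(\tau)\big)$ as $\nu\to0$, uniformly in $\tau\in[0,\tau_0]$.
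\end{lemma}

\section{Slow modes and adiabatic transfer of energy}\label{sec:slow}

Under \eqref{res}, the vector of actions $(|z_j|^2/\ld_j)_j$ can only move in the directions of $\RR_\R$. We show here that, once the network is suitably extended, every motion in these directions can be realized approximately.

\begin{definition}
A continuous map $X:[0,1]\to[0,\infty)^I$ is an \emph{admissible path} of a network if
\[
\bigg(\frac{X_j(\tau)-X_j(0)}{\ld_j}\bigg)_{j\in I}\in\RR_\R\qquad\text{for all }\tau\in[0,1].
\]
\end{definition}

\begin{proposition}\label{prop:ode}
Let $X$ be an admissible path of a network, and let $s,\dl>0$. Then there exist an extension of the network, numbers $A,T_0>0$, and a solution $z$ of the extended resonant system with the following properties.
\begin{enumerate}
\item[(a)] The new frequencies consist of a partner $\wt\ld_j$ with $|\wt\ld_j-\ld_j|\le\dl$ for each $j\in I$, and of a finite set $\mathcal S$ of further frequencies.
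\item[(b)] Denote their amplitudes by $\wt z_j$ and by $z_m$, $m\in\mathcal S$. For all $\tau\in[0,1]$ and $j\in I$, at time $\tau T_0$ we have
\[
\Big||z_j|-A\sqrt{X_j(\tau)}\Big|+\Big||\wt z_j|-A\sqrt{X_j(\tau)}\Big|\le\dl A,\qquad
\sum_{m\in\mathcal S}|m|^s|z_m|\le\dl A .
\]
\end{enumerate}
\end{proposition}

Before proving this, we deduce the corresponding statement for gKdV.

\begin{proposition}\label{prop:pde}
Let $X$ be an admissible path of a network, and let $s,\dl>0$. Then there exist $C_0>0$ and arbitrarily large $N$ for which the following holds. There are a real trigonometric polynomial $\phi$ and distinct positive integers $n_j,\wt n_j$, $j\in I$, with $n_j/N$ and $\wt n_j/N$ within $\dl$ of $|\ld_j|$, such that for every $0<\eps\le1$ the solution of \eqref{gkdv} with $u_0=\eps\phi$ is smooth up to time
\begin{equation}\label{time}
T=C_0N^{-1}\eps^{1-k},
\end{equation}
and for all $\tau\in[0,1]$,
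\begin{align}
\Big||\ft u(\tau T,n)|-\eps\sqrt{X_j(\tau)}\Big|&\le\dl\eps\qquad\text{for }n\in\{n_j,\wt n_j\},\label{main}\\
\sum_{n\ge0,\ n\notin\{n_j,\wt n_j:\,j\in I\}}\jb n^s|\ft u(\tau T,n)|&\le\dl\eps N^s.\label{rest}
\end{align}
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:ode} with $\dl/4$ in place of $\dl$, and let $D$ be a common denominator of all the frequencies. Multiplying the frequencies by $D$ gives a network with integer frequencies, whose resonant system is solved by $z(D\,\cdot)$ on $[0,T_0/D]$. For a large integer $N'$, set
\[
N=DN',\qquad\kappa=(\eps/A)^{k-1}(N')^{-2}.
\]
Then $\kappa\to0$ as $N'\to\infty$, uniformly in $\eps\le1$. Let $v$ be given by Lemma~\ref{lm:averaging}, with $S>s+1$, and define
\[
u(t,x)=\frac\eps A\,v\big((N')^3t,N'x\big).
\]
This function solves \eqref{gkdv} up to the time \eqref{time} with $C_0=T_0A^{k-1}$, and $u(0)/\eps$ does not depend on $\eps$. Take $n_j=N|\ld_j|$ and $\wt n_j=N|\wt\ld_j|$. Then \eqref{main} holds for large $N'$. In \eqref{rest}, the mean contributes $\eps/A$, the frequencies coming from $\mathcal S$ contribute at most $\dl\eps N^s/2$ for large $N'$, and the error in Lemma~\ref{lm:averaging} contributes $O(\kappa\eps N^s)$. Since $s>0$, \eqref{rest} holds for large $N'$ as well.
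\end{proof}

The rest of this section is devoted to Proposition~\ref{prop:ode}. There are two small parameters: an amplitude $\eta$, which is fixed first, and a frequency $\nu$, which is then sent to zero.

\subsection{The slow modes}

We may assume that each $X_j$ is a strictly positive trigonometric polynomial of period $2$. Indeed, extend $X$ to an even $2$-periodic function. Its Fej\'er means converge uniformly and take values in the convex hull of its range, so they are admissible. They remain admissible after we add a small positive constant to each component. We can thus write
\begin{equation}\label{fourier}
\frac{\gamma_4}{10\gamma_5}X_j(\tau)=\sum_{|q|\le L}b_{j,q}e^{i\pi q\tau}.
\end{equation}

For each small $\nu>0$, we extend the network as follows. By Lemma~\ref{lm:extension}(i), add for each $j\in I$ a partner $\wt\ld_j$ with $\wt\ld_j^3-\ld_j^3=6\nu^3(1+o(1))$ as $\nu\to0$. By Lemma~\ref{lm:curve} and Lemma~\ref{lm:extension}(ii), add for each $j\in I$ and $|q|\le L$, one after another, a triple $(m_{j,q,l})_{l=1,2,3}\in\CC(\ld_j,\wt\ld_j)$, so that
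\begin{equation}\label{limits}
\wt\ld_j\to\ld_j\quad\text{and}\quad\nu^{-1}m_{j,q,l}\to\beta_l\qquad\text{as }\nu\to0 .
\end{equation}
The new reactions are
\[
\ell_{j,q}=e_j-\wt e_j-e_{j,q,1}-e_{j,q,2}-e_{j,q,3}.
\]
We call the modes $\ld_j,\wt\ld_j$ \emph{fast} and the modes $m_{j,q,l}$ \emph{slow}. We keep the symbols $I,\ell_r,\RR$ for the original network, while $\KK$ now denotes the Hamiltonian \eqref{K} of the extended one. Neither the index set nor the reactions depend on $\nu$, and so $\KK$ does not depend on $\nu$.

We rescale the amplitudes by
\begin{equation}\label{scaling}
z_j=\eta^3Z_j,\qquad\wt z_j=\eta^3\wt Z_j,\qquad z_{j,q,l}=\eta^2\xi_{j,q,l}.
\end{equation}
We will see that, to leading order, the slow modes act on the fast ones through
\[
V_j(\xi)=\sum_{|q|\le L}\xi_{j,q,1}\,\xi_{j,q,2}\,\xi_{j,q,3},
\]
and that they evolve according to
\begin{equation}\label{model}
\frac d{d\tau}\xi_{j,q,l}=-i\beta_l|\xi_{j,q,l}|^2\xi_{j,q,l}.
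\end{equation}

\begin{lemma}\label{lm:signal}
There is a solution $\xi^0$ of \eqref{model} such that $V_j(\xi^0(\tau))=\frac{\gamma_4}{10\gamma_5}X_j(\tau)$ for all $j$ and $\tau$.
\end{lemma}

\begin{proof}
Fix $j,q$ and drop these indices. Under \eqref{model}, the moduli are constant, and $\xi_1\xi_2\xi_3$ rotates with angular velocity $2|\xi_3|^2-|\xi_1|^2-|\xi_2|^2$. Choose
\[
\xi_1(0)=\xi_2(0)=r\ge0,\qquad|\xi_3(0)|^2=r^2+\frac{\pi q}2,\qquad r^2\ge\max\Big(0,-\frac{\pi q}2\Big).
\]
The angular velocity is then $\pi q$. As $r$ varies, $r^2(r^2+\pi q/2)^{1/2}$ takes every value in $[0,\infty)$. We can therefore choose $r$ and the phase of $\xi_3(0)$ so that the product equals $b_{j,q}e^{i\pi q\tau}$. The claim follows from \eqref{fourier}.
\end{proof}

\subsection{Expansion of the Hamiltonian}

\begin{lemma}\label{lm:expansion}
In the variables \eqref{scaling}, we have
\[
\KK=-6\gamma_4\eta^8\sum_{j,q,l}|\xi_{j,q,l}|^4+\eta^{10}\KK_0(\xi;\eta)+\eta^{12}h_0(Z,\wt Z,\xi;\eta)+\eta^{15}h_1(Z,\wt Z,\xi;\eta),
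\]
where $\KK_0,h_0,h_1$ are real-valued polynomials in the amplitudes, their conjugates and $\eta$. All monomials of $h_0$ have charges in the lattice generated by the $\ell_{j,q}$. Moreover,
\begin{align}
h_0|_{\eta=0}&=\sum_{j\in I}\Big(-6\gamma_4\big(|Z_j|^4+|\wt Z_j|^4\big)+240\gamma_5\operatorname{Re}\big(Z_j\overline{\wt Z_j}\,\overline{V_j(\xi)}\big)\Big),\label{h0}\\
h_1|_{\eta=0}&=\gamma_5\Av[w_Z^5],\label{h1}
\end{align}
where $w_Z$ is formed with the original network.
\end{lemma}

\begin{proof}
The quartic part of \eqref{K} gives the first term of the expansion and the quartic terms in \eqref{h0}. Consider any other monomial of $\KK$, with $f$ fast factors, $g$ slow factors and charge $c$. Then $f+g\ge5$, the monomial carries the factor $\eta^{3f+2g}$, and we can write uniquely
\[
c=c_0+\sum_{j,q}t_{j,q}\ell_{j,q},\qquad c_0\in\RR,\quad t_{j,q}\in\Z .
\]
Let $\Pi$ be the linear map that sends $e_j$ and $\wt e_j$ to $e_j$, and sends the slow basis vectors to zero. Then $\Pi c=c_0$. Looking at $\Pi c$ and at the slow entries of $c$, we find
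\[
|c_0|\le f,\quad|c_0|\equiv f\ (\mathrm{mod}\ 2),\qquad
3\sum|t_{j,q}|\le g,\quad3\sum|t_{j,q}|\equiv g\ (\mathrm{mod}\ 2).
\]

\smallskip
\noindent\textbf{Case 1:} $f=0$. The power of $\eta$ is at least $10$, and we put the monomial in $\KK_0$.

\smallskip
\noindent\textbf{Case 2:} $f>0$ and $c_0=0$. Then $f$ is even, so $3f+2g=2(f+g)+f\ge12$. We put the monomial in $h_0$. Equality holds only if $f=2$ and $g=3$. In that case $\sum|t_{j,q}|=1$, that is, $c=\pm\ell_{j,q}$. These monomials have coefficient $5!\,\gamma_5$, which gives \eqref{h0}.

\smallskip
\noindent\textbf{Case 3:} $c_0\ne0$. Then $f\ge5$ by \eqref{five}, so $3f+2g\ge15$. We put the monomial in $h_1$. Equality holds only if $f=5$ and $g=0$. In that case $c=c_0$ and $|c_0|=5$, so the monomial involves only the original modes. This gives \eqref{h1}.
\end{proof}

Set $h=h_0+\eta^3h_1$. The equations of motion for $\KK$ become
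\begin{align}
\dot Z_j&=i\ld_j\eta^6\frac{\partial h}{\partial\overline{Z_j}},\qquad
\dot{\wt Z}_j=i\wt\ld_j\eta^6\frac{\partial h}{\partial\overline{\wt Z_j}},\label{fast}\\
\dot\xi_{j,q,l}&=-12i\gamma_4\eta^4m_{j,q,l}\Big(|\xi_{j,q,l}|^2\xi_{j,q,l}+\eta^2P_{j,q,l}(Z,\wt Z,\xi;\eta)\Big),\label{slow}
\end{align}
where the $P_{j,q,l}$ are polynomials independent of $\nu$.

\subsection{Phase-locked equilibria}

We first remove the symmetries of \eqref{fast}. Where the fast amplitudes do not vanish, write
\[
Z_j=\sqrt{\ld_jJ_j}\,e^{i\theta_j},\qquad\wt Z_j=\sqrt{\wt\ld_j\wt J_j}\,e^{i\wt\theta_j}.
\]
Here $J_j$ and $\wt J_j$ have the sign of $\ld_j$. Equation \eqref{fast} reads $\dot\theta_j=\eta^6\partial_{J_j}h$, $\dot J_j=-\eta^6\partial_{\theta_j}h$, and likewise for $(\wt\theta_j,\wt J_j)$. The function $h$ depends on the fast angles only through
\[
\varphi_r=\ell_r\cdot\theta\quad(1\le r\le R),\qquad\psi_j=\theta_j-\wt\theta_j\quad(j\in I).
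\]
These can take arbitrary values, because the $\ell_r$ are linearly independent. Let $J_j^0=X_j(0)/\ld_j$. The affine space of actions
\begin{equation}\label{affine}
J=J^0+\sum_{r}y_r\ell_r+\wt y,\qquad\wt J=J^0-\wt y,\qquad(y,\wt y)\in\R^R\times\R^I,
\end{equation}
is invariant. On it, the variable $Y=(\varphi,\psi,y,\wt y)$ satisfies
\begin{equation}\label{reduced}
\dot Y=\JJ\nabla_Y(\eta^6h).
\end{equation}
The right-hand side of \eqref{slow} is also a function of $(Y,\xi)$. Hence \eqref{slow} and \eqref{reduced} form a closed system, and each of its solutions comes from a solution of \eqref{fast}--\eqref{slow}. For fixed $\eta$, it has the form considered in Lemma~\ref{lm:adiabatic}, on the open set where all $\ld_jJ_j$ and $\ld_j\wt J_j$ are positive. By \eqref{limits}, the limiting functions are obtained by replacing $\wt\ld_j$ by $\ld_j$ and $m_{j,q,l}/\nu$ by $\beta_l$.

\begin{lemma}\label{lm:locked}
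Set $\wt\ld_j=\ld_j$. There exist $\eta_0>0$, a neighborhood $O$ of $\xi^0([0,1])$, and a map $Y_\eta(\xi)$, smooth in $(\eta,\xi)\in(-\eta_0,\eta_0)\times O$, with the following properties.
\begin{enumerate}
\item[(a)] For $0<\eta<\eta_0$, $Y_\eta(\xi)$ is a critical point of $h(\cdot,\xi;\eta)$ with negative definite Hessian.
\item[(b)] At the point $Y_0(\xi^0(\tau))$, we have $|Z_j|^2=|\wt Z_j|^2=X_j(\tau)$ for all $j\in I$.
\end{enumerate}
\end{lemma}

\begin{proof}
First take $\eta=0$ and $\xi=\xi^0(\tau)$. Write $x_j=|Z_j|^2$ and $\wt x_j=|\wt Z_j|^2$. By \eqref{h0} and Lemma~\ref{lm:signal},
\[
h_0=6\gamma_4\sum_{j\in I}\Big(-x_j^2-\wt x_j^2+4X_j(\tau)\sqrt{x_j\wt x_j}\,\cos\psi_j\Big).
\]
As a function of the unconstrained variables $(x,\wt x,\psi)$, this has a critical point at
\[
x_j=\wt x_j=X_j(\tau),\qquad\psi_j=0 .
\]
The Hessian there is negative definite. Indeed, $\sqrt{x_j\wt x_j}$ is concave, $X_j(\tau)>0$, and the mixed derivatives involving $\psi$ vanish. This critical point lies in the affine space \eqref{affine}, because $X$ is admissible. It corresponds to
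\[
\wt y=-d,\qquad\sum_ry_r\ell_r=2d,\qquad\text{where }d_j=\frac{X_j(\tau)-X_j(0)}{\ld_j}.
\]
The affine map $(y,\wt y)\mapsto(x,\wt x)$ is injective. We have thus found a critical point of $h_0$ in the variables $Y'=(\psi,y,\wt y)$, with negative definite Hessian.

Next, by \eqref{h1}, $h_1$ is a finite sum $\sum_{\alpha\in\Z^R}a_\alpha(x)\cos(\alpha\cdot\varphi)$ with $a_\alpha(x)\ge0$. By (N1), the coefficient of each $\cos\varphi_r$ is strictly positive. Hence $\varphi=0$ is a critical point of $h_1$ in the variable $\varphi$, with negative definite Hessian. Together with the previous paragraph, this defines $Y_0(\xi^0(\tau))$. It depends only on the numbers $V_j(\xi^0(\tau))$, so it is a continuous function on the compact set $\xi^0([0,1])$.

By Lemma~\ref{lm:expansion}, $h_0$ is independent of $\varphi$ for every $\eta$. For $\eta\neq0$, the critical points of $h$ are therefore the solutions of
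\[
\nabla_{Y'}(h_0+\eta^3h_1)=0,\qquad\nabla_\varphi h_1=0 .
\]
At $\eta=0$ and at the points just found, the Jacobian matrix of this system with respect to $(Y',\varphi)$ is block triangular, with negative definite diagonal blocks. The implicit function theorem and compactness give $O$, $\eta_0$ and $Y_\eta(\xi)$. After shrinking $O$ and $\eta_0$, the Hessian of $h$ at $Y_\eta(\xi)$ has the form
\[
\begin{pmatrix}B_0&O(\eta^3)\\O(\eta^3)&\eta^3B_1\end{pmatrix},
\]
with $B_0$ and $B_1$ uniformly negative definite. The Schur complement of $B_0$ is $\eta^3B_1+O(\eta^6)$, so the Hessian is negative definite for small $\eta>0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ode}]
In the time variable $\tau=12\gamma_4\eta^4\nu t$, the limiting slow equation of Lemma~\ref{lm:adiabatic} is
\[
\frac d{d\tau}\xi_{j,q,l}=-i\beta_l\Big(|\xi_{j,q,l}|^2\xi_{j,q,l}+\eta^2P_{j,q,l}\big(Y_\eta(\xi),\xi;\eta\big)\Big).
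\]
This is an $O(\eta^2)$ perturbation of \eqref{model}. For small $\eta$, its solution $\xi^\eta$ with $\xi^\eta(0)=\xi^0(0)$ stays in $O$ for $0\le\tau\le1$, and $\xi^\eta\to\xi^0$ uniformly as $\eta\to0$. By Lemma~\ref{lm:locked}(b), we can fix $\eta\in(0,\eta_0)$ so small that, at the points $Y_\eta(\xi^\eta(\tau))$, both $|Z_j|$ and $|\wt Z_j|$ are within $\dl/4$ of $\sqrt{X_j(\tau)}$.

With $\eta$ fixed, set $A=\eta^3$ and $T_0=(12\gamma_4\eta^4\nu)^{-1}$. By Lemma~\ref{lm:locked}(a) and Lemma~\ref{lm:adiabatic}, there are solutions of \eqref{slow} and \eqref{reduced} such that
\[
(Y,\xi)(\tau T_0)\to\big(Y_\eta(\xi^\eta(\tau)),\xi^\eta(\tau)\big)\qquad\text{as }\nu\to0,
\]
uniformly in $\tau\in[0,1]$. For small $\nu$, this gives the first estimate in (b), and (a) follows from \eqref{limits}. Finally, the number of slow modes is independent of $\nu$, their amplitudes are bounded, and their frequencies are $O(\nu)$. Thus $\sum_{m\in\mathcal S}|m|^s|z_m|\lesssim\nu^s$, which is at most $\dl A$ for small $\nu$. Passing from $\KK$ back to $\HH$ does not change the moduli.
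\end{proof}

\section{Growth of norms and redistribution of the energy spectrum}\label{sec:main}

It remains to produce enough admissible paths. Along any admissible path, the mass $\sum_jX_j$ and the energy $\sum_j\ld_j^2X_j$ are constant. The next proposition shows that, up to a small error, these are the only constraints.

\begin{proposition}\label{prop:paths}
Consider a network and a continuous map $X^\circ:[0,1]\to[0,\infty)^I$ such that $\sum_jX^\circ_j$ and $\sum_j\ld_j^2X^\circ_j$ are constant. For any $s,\dl>0$, there exist an extension of the network and an admissible path $X$ of the extension such that
\[
\sup_{0\le\tau\le1}\sum_j\jb{\ld_j}^{2s}\,|X_j(\tau)-X^\circ_j(\tau)|<\dl ,
\]
where the sum runs over all indices of the extension.
\end{proposition}

The proof is by duality. We start with the collision invariants of our reactions. The differentiation argument below is classical in kinetic theory; compare \cite{ZS}. No regularity needs to be assumed here, because the triples of small frequencies force continuity.

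\begin{lemma}\label{lm:collision}
Let $f:\R\to\R$ be odd, with $f(x)=O(|x|)$ as $x\to0$. Suppose that
\begin{equation}\label{collision}
f(a)-f(b)=f(m_1)+f(m_2)+f(m_3)
\end{equation}
for every close pair $(a,b)$ and every $m\in\CC(a,b)$ with nonzero entries. Then $f$ is a linear combination of $x$ and $x^3$.
\end{lemma}

\begin{proof}
Taking $m$ as in Lemma~\ref{lm:curve}(ii), we get $|f(a)-f(b)|\lesssim|\nu(a,b)|\to0$ as $b\to a\ne0$. So $f$ is continuous. The hypotheses are invariant under dilations, so they also hold for $\int f(e^yx)\chi(y)\,dy$ with $\chi\in C_c^\infty(\R)$. These functions approximate $f$ pointwise, and we may therefore assume that $f$ is smooth away from zero.

Let $U$ be the set of points with nonzero entries that lie on $\CC(a,b)$ for some close pair. It is nonempty and invariant under multiplication by nonzero scalars. It is also open, because $(a,b)\mapsto(a-b,a^3-b^3)$ is a local diffeomorphism where $a^2\ne b^2$. By \eqref{collision}, $\sum f(m_l)$ is constant along each curve. By Lemma~\ref{lm:curve}(i) and the Lagrange multiplier rule, for each $m\in U$ there are $\alpha_0,\alpha_1\in\R$ such that
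\[
f'(m_l)=\alpha_0+\alpha_1m_l^2,\qquad l=1,2,3 .
\]
Choose $m\in U$ with $m_1^2\ne m_2^2$. Then $\alpha_0$ and $\alpha_1$ are determined by $m_1$ and $m_2$. Varying $m_3$ alone, we find that $f'(x)=\alpha_0+\alpha_1x^2$ near $m_3$. By dilating $m$, we get such a formula near every $x>0$. The coefficients are locally constant, and hence constant on $(0,\infty)$. Since $f$ is odd and continuous, the claim follows.
\end{proof}

\begin{lemma}\label{lm:generation}
Consider a network and a vector $d\in\R^I$ with $d\cdot\ld=d\cdot\ld^3=0$. Let $s,\dl>0$ and $\omega(x)=|x|\jb x^{2s}$. Then there exist an extension and a real linear combination $D$ of its reactions such that
\[
\sum_j\omega(\ld_j)|D_j-d_j|<\dl .
\]
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the Banach space of functions $g:(0,\infty)\to\R$ with $\|g\|=\sum_{x>0}\omega(x)|g(x)|<\infty$. For $x\ne0$, let $[x]=\sgn(x)\mathbf 1_{\{|x|\}}\in\mathcal B$. A bounded linear functional on $\mathcal B$ is determined by its values $f(x)$ on the elements $[x]$, and $f$ is odd with $|f|\lesssim\omega$. Suppose that the functional vanishes on $[a]-[b]-\sum_l[m_l]$ for all $(a,b,m)$ as in Lemma~\ref{lm:collision}. Then $f$ is a combination of $x$ and $x^3$, so the functional vanishes on $\sum_jd_j[\ld_j]$. By the Hahn-Banach theorem, there are finitely many such $(a_r,b_r,m_r)$ and real numbers $t_r$ with
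\begin{equation}\label{HB}
\Big\|\sum_rt_r\Big([a_r]-[b_r]-\sum_{l}[m_{r,l}]\Big)-\sum_jd_j[\ld_j]\Big\|<\dl .
\end{equation}
The numbers in \eqref{HB} need not be rational, and they need not satisfy (N2). We replace them by a network in three steps, which depend on a small parameter $\rho>0$.

\smallskip
\noindent\textbf{Step 1.} Let $F$ be the finite set of absolute values of all the numbers $\ld_j,a_r,b_r,m_{r,l}$. To each $x\in F$ we assign a positive number $\hat x$. If $x=|\ld_j|$ for some $j\in I$, let $\hat x=x$. Otherwise, let $\hat x$ be a new frequency within $\rho$ of $x$, added by Lemma~\ref{lm:extension}(i). For negative $x$ with $|x|\in F$, set $\hat x=-\widehat{|x|}$.

\smallskip
\noindent\textbf{Step 2.} For each $r$, add five new frequencies $a_r',b_r',m'_{r,1},m'_{r,2},m'_{r,3}$ within $\rho$ of the unprimed ones, with $m_r'\in\CC(a_r',b_r')$, together with the corresponding reaction. This is possible by Lemmas~\ref{lm:curve} and~\ref{lm:extension}. Indeed, by the submersion property, $\CC(a',b')$ passes as near to $m_r$ as we wish if $(a',b')$ is near enough to $(a_r,b_r)$.

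\smallskip
\noindent\textbf{Step 3.} Let $x'$ be any frequency added in Step 2, and let $x$ be the number that it approximates. For small $\rho$, $(x',\hat x)$ is a close pair. Using Lemma~\ref{lm:curve}(ii), (iii) and Lemma~\ref{lm:extension}(ii), add a triple $m''\in\CC(x',\hat x)$ of size $O(\rho^{1/3})$, with the reaction $e(x')-e(\hat x)-\sum_le(m''_l)$. Do this for each $x'$.

\smallskip
Now combine the reactions of Step 2 with the coefficients $t_r$, and use the reactions of Step 3 to replace each $e(x')$ by $e(\hat x)$. We obtain a combination of reactions of the form
\[
D=\sum_rt_r\Big(e(\hat a_r)-e(\hat b_r)-\sum_le(\hat m_{r,l})\Big)+D',
\]
where $D'$ is supported on the triples of Step 3 and $\sum_j|D'_j|\le15\sum_r|t_r|$. The weight $\omega$ is $O(\rho^{1/3})$ on these triples. Hence, as $\rho\to0$, the sum $\sum_j\omega(\ld_j)|D_j-d_j|$ converges to the left-hand side of \eqref{HB}.
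\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:paths}]
Let $d_j(\tau)=(X_j^\circ(\tau)-X_j^\circ(0))/\ld_j$. The vectors $d(\tau)$ lie in the subspace of $\R^I$ orthogonal to $\ld$ and $\ld^3$. Write $d(\tau)=\sum_q\alpha_q(\tau)d^q$ in a basis $(d^q)$ of this subspace, with continuous coefficients $\alpha_q$. Applying Lemma~\ref{lm:generation} to each $d^q$ in turn, with a small tolerance $\dl'$, we obtain one extension and vectors $D^q$ in the span of its reactions. Set
\[
D(\tau)=\sum_q\alpha_q(\tau)D^q,\qquad
\rho_j=|\ld_j|\sum_q\|\alpha_q\|_{L^\infty}|D_j^q-d_j^q|,
\]
and define $X_j(\tau)=X_j^\circ(0)+\ld_jD_j(\tau)+\rho_j$. Then
\[
X_j(\tau)-X_j^\circ(\tau)=\ld_j\big(D_j(\tau)-d_j(\tau)\big)+\rho_j\in[0,2\rho_j].
\]
Thus $X$ is nonnegative and admissible. Since $\sum_j\jb{\ld_j}^{2s}\rho_j\le\dl'\sum_q\|\alpha_q\|_{L^\infty}$, it suffices to take $\dl'$ small.
\end{proof}

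We can now prove the two theorems.

\begin{proof}[Proof of Theorem~\ref{th:growth}]
For an admissible path $X$, define
\[
\NN(\tau)=\Big\||\ld_j|^s\sqrt{X_j(\tau)}\Big\|_{\ell^p_j}.
\]
Apply Proposition~\ref{prop:pde} with a tolerance $\dl'$ and with $\eps=cN^{-s}$, where $c>0$ is fixed and $N$ is large. Each index $j$ accounts for the four frequencies $\pm n_j,\pm\wt n_j$. By \eqref{main} and \eqref{rest},
\[
\|u(\tau T)\|_{\FL^{s,p}}=c\big(4^{1/p}\NN(\tau)+o(1)\big)\qquad\text{as }\dl'\to0\text{ and }N\to\infty .
\]
It is therefore enough to find admissible paths for which $\NN(1)/\NN(0)$ is arbitrarily large, and then to choose $c$. A reversed admissible path is admissible, so an arbitrarily small ratio serves equally well. Note also that, for fixed $c$ and $\dl'$, \eqref{time} gives $T\sim N^{(k-1)s-1}$. This tends to zero if $s<\frac1{k-1}$.

\smallskip
\noindent\textbf{Case 1:} $p=2$ and $s\ne1$. For large $Q$, use Lemma~\ref{lm:extension}(i) to choose a network with three frequencies $\ld_1\sim Q^{-1}$, $\ld_2\sim1$, $\ld_3\sim Q$. Let $X^\circ$ be the segment from $(0,1,0)$ to $(1-\vartheta,0,\vartheta)$, where
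\[
\vartheta=\frac{\ld_2^2-\ld_1^2}{\ld_3^2-\ld_1^2}\sim Q^{-2}.
\]
Mass and energy are constant along $X^\circ$. Proposition~\ref{prop:paths}, with a small enough tolerance, gives an admissible path with
\[
\NN(0)^2\sim1,\qquad\NN(1)^2\sim Q^{-2s}+Q^{2s-2}.
\]
As $Q\to\infty$, the ratio tends to infinity if $s>1$, and to zero if $0<s<1$.

\smallskip
\noindent\textbf{Case 2:} $p\ne2$. For a large integer $Q$ and a small $\rho>0$, choose a network with frequencies $\ld_0,\dots,\ld_Q\in(1,1+\rho)$. For each $1\le q\le Q$, add a triple of size $O(\rho^{1/3})$ on $\CC(\ld_q,\ld_0)$, with reaction $\ell_q$. Let $D=Q^{-1}\sum_q\ell_q$ and
\[
X_j(\tau)=(1-\tau)\max(-\ld_jD_j,0)+\tau\max(\ld_jD_j,0).
\]
This path is admissible, since $X_j(\tau)-X_j(0)=\tau\ld_jD_j$. As $\rho\to0$, we have $\NN(0)\to1$ and $\NN(1)\to Q^{\frac1p-\frac12}$. As $Q\to\infty$, this tends to infinity if $p<2$, and to zero if $p>2$.
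\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:spectrum}]
For $X\in[0,\infty)^I\setminus\{0\}$, set
\[
\Sigma[X]=\frac{\sum_j\ld_j^2X_j\,\boldsymbol\delta_{|\ld_j|}}{\sum_j\ld_j^2X_j}.
\]
The family $\{\sigma_\tau\}$ is weakly compact, and hence tight. Given $\rho>0$, choose a continuous partition of unity $\chi_1,\dots,\chi_Q$ on $[0,\infty)$ such that $\chi_1,\dots,\chi_{Q-1}$ are supported in intervals of length $\rho$, and $\int\chi_Q\,d\sigma_\tau\le\rho$ for all $\tau$. The weights $\pi_q(\tau)=\int\chi_q\,d\sigma_\tau$ are continuous and add up to one. By Lemma~\ref{lm:extension}(i), there is a network with positive frequencies $\ld_q$ in the support of $\chi_q$. If $\rho$ is small, then
\[
\sup_\tau\dist\Big(\sum_{q=1}^Q\pi_q(\tau)\boldsymbol\delta_{\ld_q},\ \sigma_\tau\Big)<\frac\dl4 .
\]

This discrete path need not conserve mass. To correct it, add a small frequency $\ld_0>0$ with $2\ld_0^2\le\min_{q\ge1}\ld_q^2$, which will serve as a reservoir. Let $B=2\max_{q\ge1}\ld_q^{-2}$, and define
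\[
X_q^\circ(\tau)=\frac{\pi_q(\tau)}{\ld_q^2-\ld_0^2}\quad(1\le q\le Q),\qquad
X_0^\circ(\tau)=B-\sum_{q=1}^QX_q^\circ(\tau)\ge0 .
\]
Then $\sum_{q\ge0}X_q^\circ=B$ and $\sum_{q\ge0}\ld_q^2X_q^\circ=1+B\ld_0^2$ are constant. If $\ld_0$ is small enough, then $\dist(\Sigma[X^\circ(\tau)],\sigma_\tau)<\dl/2$ for all $\tau$.

Proposition~\ref{prop:paths} with $s=1$ now gives an admissible path $X$ with $\dist(\Sigma[X(\tau)],\sigma_\tau)<3\dl/4$ for all $\tau$. Apply Proposition~\ref{prop:pde} to $X$, with $s=1$ and a small enough tolerance, and set $T=C_0/N$. By \eqref{main} and \eqref{rest}, the measure $\sigma_N[u(\tau\eps^{1-k}T)]$ is within $\dl/8$ of $\Sigma[X(\tau)]$ for all $\tau\in[0,1]$ and $0<\eps\le1$. This proves the theorem.
\end{proof}

\appendix

\section{Rational points on the resonance curves}\label{ap:curve}

We use Mazur's theorem \cite{Maz} in the following form: a rational torsion point on an elliptic curve over $\Q$ has order at most $12$.

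\begin{proof}[Proof of Lemma~\ref{lm:curve}]
Let $\nu=\nu(a,b)$ and $\epsilon=(a-b)/\nu$. As $b/a\to1$,
\[
|\nu/a|\sim|b/a-1|^{1/3}\to0,\qquad|\epsilon|\sim|b/a-1|^{2/3}\to0 .
\]
Substitute $m=\nu y$, eliminate $y_3$ and homogenize. This identifies the projective closure of $\CC(a,b)$, over $\R$, with
\[
E_\epsilon:\quad y_1^3+y_2^3+(\epsilon y_0-y_1-y_2)^3+6y_0^3=0 .
\]
The curve $E_0$ is given by $y_1y_2(y_1+y_2)=2y_0^3$. It is smooth, and the projection to $[y_1:y_2]$ is a homeomorphism from its real locus onto the real projective line. Hence, for small $\epsilon$, the curve $E_\epsilon$ is smooth and its real locus is a circle. This proves (i). The curve $E_0$ contains $[1:1:1]$, which corresponds to $y=\beta$, so (ii) follows from the implicit function theorem.

Now let $a,b\in\Q$. The projective closure of $\CC(a,b)$ is an elliptic curve over $\Q$, whose origin we take to be the point at infinity in the direction $(1,-1,0)$. On $E_\epsilon$, this is the point $\mathcal O=[0:1:-1]$. The rational point $(a,-b,0)\in\CC(a,b)$ corresponds to
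\[
P=[\nu/a:1:-b/a]\in E_\epsilon .
\]
Thus $P\ne\mathcal O$, and $P\to\mathcal O$ as $b/a\to1$. For each $q\ge1$, the $q^2$ complex points of $E_\epsilon$ whose order divides $q$ are distinct and depend continuously on $\epsilon$ near zero. Hence some fixed neighborhood of $\mathcal O$ contains no point of $E_\epsilon$ of order $2,\dots,12$, for all small $\epsilon$. If $c_*$ is small, Mazur's theorem shows that $P$ has infinite order. Its multiples correspond to rational points. They form an infinite subgroup of the circle group $E_\epsilon(\R)$, and so they are dense. This proves (iii).
\end{proof}

\section{Proof of Lemmas~\ref{lm:averaging} and~\ref{lm:adiabatic}}\label{ap:lemmas}

\begin{proof}[Proof of Lemma~\ref{lm:averaging}]
Since $\HH$ has real coefficients, $\dot z^\pm_j=\pm i\ld_j\,\partial_{\bar z_j}\HH(z^\pm)$. Let $v_0(t,x)=1+w_{z^\pm(\kappa t)}(t,x)$, and expand
\[
v_0^k=\sum_{(n,\Omega)\in\Z^2}F_{n,\Omega}\big(z^\pm(\kappa t)\big)e^{i(nx+\Omega t)}.
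\]
This is a finite sum with polynomial coefficients, and $F_{\ld_j,\ld_j^3}=\partial_{\bar z_j}\HH$. By (N2), the terms with $\Omega=n^3$ have $n=0$ or $n=\pm\ld_j$. Their contribution to $\pm\kappa\dx(v_0^k)$ is therefore exactly $(\dt+\dx^3)v_0$. To remove the other terms, define the real-valued function
\[
v_1=\pm\sum_{\Omega\ne n^3}\frac n{\Omega-n^3}F_{n,\Omega}\big(z^\pm(\kappa t)\big)e^{i(nx+\Omega t)},
\]
and let $v_{\rm app}=v_0+\kappa v_1$. Then
\[
(\dt+\dx^3)v_{\rm app}=\pm\kappa\dx(v_{\rm app}^k)+O(\kappa^2)
\]
in every Sobolev norm, uniformly on $[0,T_0/\kappa]$.

By the classical local theory \cite{Ka}, \eqref{veq} has a smooth solution for as long as its $H^2$-norm stays bounded. The difference $r=v-v_{\rm app}$ satisfies $\|r(0)\|_{H^S}\lesssim\kappa$ and
\[
(\dt+\dx^3)r=\pm\kappa k\Big(v^{k-1}\dx r+\big(v^{k-1}-v_{\rm app}^{k-1}\big)\dx v_{\rm app}\Big)+O(\kappa^2).
\]
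For $S\ge2$, the Leibniz rule and an integration by parts give $|\langle f\dx r,r\rangle_{H^S}|\lesssim\|f\|_{H^S}\|r\|_{H^S}^2$. Also, $H^S(\T)$ is an algebra and $v_{\rm app}$ is bounded in $H^{S+1}(\T)$. Hence, as long as $\|r\|_{H^S}\le1$,
\[
\frac d{dt}\|r\|_{H^S}^2\lesssim\kappa\|r\|_{H^S}^2+\kappa^2\|r\|_{H^S}.
\]
For small $\kappa$, Gronwall's inequality and a continuity argument give $\|r(t)\|_{H^S}\lesssim\kappa$ on $[0,T_0/\kappa]$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:adiabatic}]
Let $O'\subset O$ be a compact neighborhood of $\xi_*([0,\tau_0])$. By the implicit function theorem, for small $\nu$ the function $G_\nu(\cdot,\xi)$ has a critical point $Y^\nu(\xi)$, and $Y^\nu\to Y_*$ with all derivatives on $O'$. Set $\zeta=Y-Y^\nu(\xi)$ and
\[
E(\zeta,\xi)=G_\nu\big(Y^\nu(\xi),\xi\big)-G_\nu\big(Y^\nu(\xi)+\zeta,\xi\big).
\]
Both $E$ and $\nabla_\zeta E$ vanish at $\zeta=0$, for every $\xi$. Hence there is $\zeta_0>0$ such that, for $|\zeta|\le\zeta_0$ and $\xi\in O'$,
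\[
E\sim|\zeta|^2,\qquad|\nabla_\zeta E|\lesssim|\zeta|,\qquad|\nabla_\xi E|\lesssim|\zeta|^2,
\]
uniformly in $\nu$. The equation for $\zeta$ is
\[
\dot\zeta=-\JJ\nabla_\zeta E-\nu\,DY^\nu(\xi)\,g_\nu\big(Y^\nu(\xi)+\zeta,\xi\big).
\]
We absorb the leading part of the last term into the energy. Define
\[
b(\xi)=\JJ^{-1}DY^\nu(\xi)\,g_\nu\big(Y^\nu(\xi),\xi\big),\qquad\wt E=E+\nu\,b(\xi)\cdot\zeta+C\nu^2,
\]
with $C$ so large that $\wt E\sim|\zeta|^2+\nu^2$. Then $\dot\zeta=-\JJ\nabla_\zeta\wt E+O(\nu|\zeta|)$. Since $\JJ$ is antisymmetric and $\dot\xi=O(\nu)$,
\[
\Big|\frac d{dt}\wt E\Big|\lesssim\nu|\zeta|\,|\nabla_\zeta\wt E|+\nu|\nabla_\xi\wt E|\lesssim\nu\big(|\zeta|^2+\nu|\zeta|\big)\lesssim\nu\wt E .
\]

Take the solution with $\zeta(0)=0$ and $\xi(0)=\xi_*(0)$. By Gronwall's inequality, $|\zeta(t)|\lesssim\nu$ for $t\le\tau_0/\nu$, as long as $|\zeta|\le\zeta_0$ and $\xi\in O'$. On the same interval, in the time variable $\tau=\nu t$,
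\[
\frac{d\xi}{d\tau}=g\big(Y_*(\xi),\xi\big)+o(1).
\]
A second application of Gronwall's inequality shows that $\xi(\tau/\nu)-\xi_*(\tau)\to0$ uniformly. For small $\nu$, a continuity argument extends both estimates to $[0,\tau_0/\nu]$.
\end{proof}

\end{document}
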